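\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{THM}{Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\Sw}{\mathrm{Sw}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Superlinear average-case lower bounds for arithmetic circuits over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, over every sufficiently large finite field $\F_q$, an arithmetic circuit needs $\Omega(n\log q)$ multiplications to compute an explicit power sum in $n$ variables as a function, or even to agree with it on a $1/q+q^{-n/10}$ fraction of the inputs. There is no restriction on depth or degree, and the bound is superlinear as soon as $q$ tends to infinity. The proof combines Deligne's theorem with a complexity measure for sheaves that can be followed one variable at a time.
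\end{abstract}

\section{Introduction}

An {\em arithmetic circuit} over the field $\F_q$ starts from variables $x_1,\ldots,x_n$ and constants, and builds a polynomial using sums and products. As usual, linear combinations are free and only the remaining products are counted. The circuit computes a polynomial $P$ {\em formally} if its output equals $P$ in $\F_q[x_1,\ldots,x_n]$. It computes $P$ {\em as a function} if the two agree at every point of $\F_q^n$. The second notion is the one that matters when we wish to evaluate $P$. Lower bounds for it are harder to prove, since the circuit may output any of the polynomials that represent the same function.

For formal computation, the classical result is due to Baur and Strassen \cite{BS83}. They showed that all partial derivatives of a polynomial can be computed at three times its cost. Together with the degree bound \cite{Str73}, this shows that the power sum
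$$P_D(x)=x_1^D+\cdots+x_n^D$$
needs $\Omega(n\log D)$ products when $D$ is prime to the characteristic, and that the resultant and the discriminant, as functions of the roots, need $\Omega(n\log n)$. (Logarithms are to base two.) The recent work \cite{Gen26} on general circuits is also about formal equality.

A circuit with $s$ products has degree at most $2^s$, so the two notions coincide when $q>2^s$. This transfers a superlinear bound to functions only if $q$ is more than exponential in $n$. Strassen \cite{Str76} showed that the degree bound survives over fields of polynomial size for maps with {\em many outputs}, such as the list of all elementary symmetric functions. The passage to a single output does not survive, because the values of a polynomial do not determine its derivatives: $x^q-x$ vanishes on $\F_q$ and has derivative $-1$. Forbes, Kumar and Saptharishi \cite{FKS16} discuss this obstacle and raise the question of which formal lower bounds have functional analogues. Their bounds, like those of Grigoriev and Razborov \cite{GR00}, are for circuits of small depth. Exponentially small correlation bounds are known against polynomials of low degree, by Deligne's theorem \cite{Del74} over large fields and by \cite{CHL26} over $\F_2$. Ben-Or \cite{Ben94} proved superlinear bounds for computation trees in positive characteristic, over algebraically closed fields. To our knowledge, no superlinear lower bound was known for general circuits computing an explicit single-valued function over a field of polynomial size, even in the worst case.

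In this paper we prove such a bound. It holds on average, with exponentially small advantage, and in a model that also allows divisions and branching. A {\em computation tree} has three kinds of internal nodes: a product $\alpha\beta$, an inversion $1/\alpha$, and a test `$\alpha=0$?' with two children. Here $\alpha$ and $\beta$ are affine forms over $\F_q$ in the inputs and in the values computed earlier on the path. Each leaf outputs another such form, and no input may lead to an inversion of zero. The {\em cost} of the tree is the largest number of internal nodes on a path. A circuit with $s$ products is a tree of cost $s$. For a positive integer $D$ we write
$$\Delta=\min\{D,\ \sqrt q/D\}.$$

\begin{THM}\label{THM-main}
Let $D$ be prime to $q$ and suppose that $\Delta\ge 2^{26}$. Let $T$ be a computation tree over $\F_q$ of cost at most $\frac1{20}n\log\Delta$, and let $x$ be uniform in $\F_q^n$. Then
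$$\Pr[T(x)=P_D(x)]\le \frac1q+\Delta^{-n/2}.$$
Moreover, for every $u\in\F_q$ and every set $S$ of leaves,
$$\Big|\Pr[x\text{ reaches }S\text{ and }P_D(x)=u]-\frac1q\Pr[x\text{ reaches }S]\Big|\le\Delta^{-n/2}.$$
\end{THM}

For every $q\ge2^{105}$ one can take $D$ close to $q^{1/4}$. Then trees of cost $\frac1{100}n\log q$ agree with $P_D$ on at most a $1/q+q^{-n/10}$ fraction of the inputs. The bound is superlinear whenever $q\to\infty$, however slowly, and it is $\Omega(n\log n)$ for $q=n^{\Theta(1)}$. By averaging, it also holds for randomized trees. The order $n\log q$ is optimal for this function, and a larger order for any explicit function in characteristic two would give a superlinear lower bound for Boolean circuits (see Section~\ref{sec-explicit}). We have not tried to optimize the constants.

The same argument applies to two more of the examples in \cite{BS83}. It does not cover their remaining example, a single elementary symmetric function.

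\begin{THM}\label{THM-res}
For every $\eps>0$ there is $c>0$ such that the following holds for all large $n$ and all $q$ with $n^{2+\eps}\le q\le2^n$. A computation tree over $\F_q$ that computes either the resultant $\prod_{i,j\le n}(x_i-y_j)$ or the discriminant $\prod_{i<j\le2n}(z_i-z_j)^2$ correctly on half of the inputs has cost at least $cn\log n$.
\end{THM}

We also obtain an unconditional pseudorandom generator with linear stretch against circuits of superlinear size.

\begin{THM}\label{THM-prg}
Let $q\ge\max\{n,2^{105}\}$ and $m=\lfloor n/40\rfloor$. There is an explicit map $G:\F_q^n\to\F_q^{n+m}$ with the following property. For every computation tree of cost at most $\frac1{200}n\log q$ whose leaves accept or reject, the probabilities of accepting $G(x)$, for uniform $x$, and of accepting a uniform point of $\F_q^{n+m}$ differ by at most $q^{-n/40}$.
\end{THM}

The proof replaces the degree of the gradient by an Euler characteristic $\rho$, which is at most $2^{O(n+s)}$ for a computation with $s$ steps. We then sum against the hard function one variable at a time. At each step the sheaf that describes the partial sum splits into two parts. One part gains square-root cancellation, and its measure grows by a factor of about $D$ at most. The other part gains nothing, but its measure {\em shrinks} by a factor of about $D$. Bounds for Betti numbers and zeta functions have been used to measure computations before, in particular in \cite{Ben94}. Generic twists and elimination of one coordinate at a time are familiar from generic vanishing theorems \cite{KL85,GL96,BaS26}. The general complexity theory for sheaves in \cite{SFFK23} has constants that depend on the dimension; what we need here is that the loss in one step does not.

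Section~\ref{sec-construction} defines the hard functions and the generator. Section~\ref{sec-analysis} proves a correlation bound that covers all of them. Section~\ref{sec-explicit} chooses the parameters and discusses tightness, and Section~\ref{sec-final} derives the three theorems.

\section{The construction}\label{sec-construction}

Let $p$ be the characteristic of $\F_q$ and fix a nontrivial additive character $\psi$ of $\F_q$. Multiplicative characters are extended by $\chi(0)=0$. We call a function $\varphi:\F_q\to\mathbb C$ a {\sf factor of degree $D$} if it is of one of two kinds.
\begin{itemize}
\item {\em Additive:} $\varphi(z)=\psi(H(z))$, where $H\in\F_q[z]$ has degree $D$ and $p\nmid D$.
\item {\em Multiplicative:} $\varphi(z)=\prod_{j=1}^D\chi_j(z-y_j)$, where $y_1,\ldots,y_D\in\F_q$ are distinct and $\chi_1,\ldots,\chi_D$ are nontrivial multiplicative characters.
\end{itemize}
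Our hard functions are the products $\varphi_1(x_1)\cdots\varphi_n(x_n)$ of factors of degree $D$. A nontrivial additive character of $P_D$ has this form. So does a nontrivial multiplicative character of the resultant, once the $y_j$ are fixed at distinct values.

For the generator, let $r_1,\ldots,r_n\in\F_q$ be distinct and let $A$ be the $m\times n$ matrix with entries $r_j^{i-1}$. We set
$$G(x)=\big(x,\ A\cdot(x_1^D,\ldots,x_n^D)^t\big).$$
The device of applying such a matrix to coordinate-wise powers, so that every nonzero combination of the outputs involves most of the variables, is taken from the affine extractor of Bourgain, Dvir and Leeman \cite{BDL16}.

\section{The analysis}\label{sec-analysis}

For a leaf $v$ of a tree, let $\one_v(x)$ indicate that the input $x$ reaches $v$. This section proves the following estimate.

\begin{thm}\label{thm-corr}
Let $D\ge4$ and let $\varphi_1,\ldots,\varphi_n$ be factors of degree $D$. For every computation tree $T$ of cost $s$ and every $\theta\in\F_q$,
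$$\sum_{v}\Big|\E_{x\in\F_q^n}\Big[\one_v(x)\,\psi(\theta T(x))\prod_{i=1}^n\varphi_i(x_i)\Big]\Big|\le3\cdot50^s\Big(\frac{15}{\Delta}\Big)^n,$$
where $v$ runs over the leaves of $T$. If $\Delta\ge2^{26}$ and $s\le\frac1{20}n\log\Delta$, the right side is at most $\Delta^{-n/2}$.
\end{thm}

\subsection{Preliminaries}

Fix a prime $\ell\ne p$ and identify $\Ql$ with $\mathbb C$. All sheaves are constructible $\Ql$-sheaves. Cohomology is taken with compact supports over an algebraically closed field $k\supset\F_q$, and is unchanged if $k$ is enlarged. We write $\Eu(X,K)=\sum_j(-1)^j\dim H^j_c(X,K)$, and $\cL_\psi(f)$ for the Artin--Schreier sheaf of a regular function $f$.

A factor $\varphi$ is the trace function of a sheaf $\cL$ on $\A^1$. In the additive case $\cL=\cL_\psi(H)$. In the multiplicative case $\cL$ is the tensor product of the Kummer sheaves of the $\chi_j(z-y_j)$, extended by zero at the $y_j$. It is then tame everywhere and has nontrivial monodromy at each $y_j$.

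We need two estimates. The first follows from the trace formula and \cite[Section 3.3]{Del80}.

\begin{thm}[Deligne]\label{thm-deligne}
Let $X$ be a variety over $\F_q$ and let $\cF$ be a lisse sheaf on $X$, pure of weight $0$, with trace function $t_\cF$. Then
$$\Big|\sum_{x\in X(\F_q)}t_\cF(x)\Big|\le\sum_j q^{j/2}\dim H^j_c(X,\cF).$$
\end{thm}

The second is from \cite{Kat01}; see \cite{WZ25} for this form of the statement and for sharper constants.

\begin{thm}[Katz]\label{thm-katz}
Let $V\subset\A^N$ be defined over a finite extension of $\F_q$ by $r$ polynomials of degree at most $d$, and let $f$ be a polynomial of degree at most $d$. Then $\sum_j\dim H^j_c(V,\cL_\psi(f))\le3(d+2)^{N+r}$.
\end{thm}

Next we list the standard facts about perverse sheaves that we use. The first four are in \cite[Sections 4.1--4.3 and 5.2]{BBD82}. For the last, see \cite{KL85} and \cite[Theorem 1.3.2.3]{Lau87}.

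\begin{lem}\label{lem-perv}
\begin{enumerate}
\item Perverse sheaves form an abelian category in which every object has finite length. A lisse sheaf on a smooth variety of dimension $m$, shifted by $[m]$, is perverse.
\item Tensoring with a lisse sheaf, restriction to an open set, and extension by zero along an affine open immersion preserve perversity.
\item If $\pi:\A^m\to\A^{m-1}$ forgets a coordinate and $K$ is perverse, then the perverse cohomology of $R\pi_!K$ lies in degrees $0$ and $1$.
\item A simple perverse sheaf on $\A^1$ is either a rank one skyscraper, or $\cF[1]$ where $\cF$ is the middle extension of an irreducible lisse sheaf on a dense open set.
\item The Fourier transform in one coordinate preserves perversity. That is, if $K$ is perverse on $\A^1_z\times\A^{m-1}$ and $\pi$ forgets $z$, then $R\pi_!(K\otimes\cL_\psi(bz))[1]$ is perverse on $\A^1_b\times\A^{m-1}$.
\end{enumerate}
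\end{lem}

On the line, Euler characteristics are given by the Grothendieck--Ogg--Shafarevich formula. Let $\cG$ be a sheaf on $\A^1$ of generic rank $r$, with slopes $\lambda_1,\ldots,\lambda_r$ at infinity. Then
\begin{equation}\label{eq-gos}
-\Eu(\A^1,\cG)=c(\cG)+\sum_{i=1}^r(\lambda_i-1),\qquad
c(\cG)=\sum_{z\in k}\big(r-\dim\cG_z+\Sw_z\cG\big).
\end{equation}
If $p\nmid\deg H$, the sheaf $\cL_\psi(H)$ has slope $\deg H$ at infinity. Tensoring with a rank one sheaf of slope $\sigma$ changes a slope $\lambda\neq\sigma$ to $\max\{\lambda,\sigma\}$, and changes the slope $\sigma$ to slopes that are at most $\sigma$. Tensoring with a tame rank one sheaf changes no slopes. See \cite[Chapters 1 and 2]{Kat88} for these facts.

Finally, we reduce trees to computations without tests. A {\sf program of length $s$} is a sequence $u_1,\ldots,u_s$ in which each $u_j$ is a product $\alpha_j\beta_j$ or an inverse $1/\alpha_j$ of affine forms over $\F_q$ in $x,u_1,\ldots,u_{j-1}$. Its {\sf domain} $U\subset\A^n$ is the open set on which no zero is inverted. An {\sf output} is any affine form in $x,u_1,\ldots,u_s$, viewed as a regular function on $U$. The $s$ equations $u_j=\alpha_j\beta_j$ or $u_j\alpha_j=1$ define a closed subvariety of $\A^{n+s}$ that projects isomorphically onto $U$. In particular $U$ is affine.

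\begin{lem}\label{lem-leaf}
Let $v$ be a leaf of a tree $T$ of cost $s$. As a function on $\F_q^n$, the product $\one_v(x)\psi(\theta T(x))$ is an average of functions $\one_U(x)\psi(f(x))$, where $U$ is the domain and $f$ is an output of a program of length at most $s$.
\end{lem}

\begin{proof}
Follow the path to $v$, keeping its products and inversions. Replace each test answered by `$\alpha\ne0$' with an inversion of $\alpha$. This gives a program of length at most $s$, with some domain $U$. Let $\alpha_1,\ldots,\alpha_r$ be the forms in the tests answered by `$\alpha=0$', and let $\gamma$ be the form at the leaf. An input reaches $v$ exactly when it lies in $U$ and all the $\alpha_i$ vanish on it. Hence
$$\one_v(x)\psi(\theta T(x))=\E_{\mu\in\F_q^r}\Big[\one_U(x)\,\psi\Big(\theta\gamma+\sum_i\mu_i\alpha_i\Big)\Big].\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{thm-corr}}

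We begin by defining the complexity measure. Let $e=2$ if $p$ is odd and $e=3$ if $p=2$, so that $p\nmid e$ and $2\le e<D$. Let $a_1,b_1,\ldots,a_m,b_m$ be independent indeterminates over $k$, and put $\tau_i(z)=a_iz^e+b_iz$. For a perverse sheaf $K$ on $\A^m$ over $k$, define
$$\rho(K)=\Eu\Big(\A^m,\ K\otimes\cL_\psi\big(\tau_1(x_1)+\cdots+\tau_m(x_m)\big)\Big),$$
computed over the algebraic closure of $k(a,b)$. By constructibility, we get the same number if we substitute for $(a,b)$ any point in a suitable dense open subset of $k^{2m}$.

Let $\pi_i$ forget the coordinate $x_i$, and define
$$\Phi_iK=R\pi_{i!}\big(K\otimes\cL_\psi(\tau_i(x_i))\big)$$
over the algebraic closure of $k(a_i,b_i)$.

\begin{claim}\label{cla-exact}
The functor $\Phi_i$ preserves perversity, and hence commutes with perverse cohomology. For perverse $K$ we have $\rho(K)=\dim\Phi_1\cdots\Phi_mK$. In particular, $\rho$ is nonnegative, and it is additive in short exact sequences.
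\end{claim}

\begin{proof}
Over the algebraic closure of $k(a_i)$, the complex $K\otimes\cL_\psi(a_ix_i^e)$ is perverse. So is its Fourier transform in the coordinate $x_i$, which lives on $\A^1_{b_i}\times\A^{m-1}$. Restricting a perverse sheaf to the geometric generic fiber over $\A^1_{b_i}$ and shifting by $[-1]$ gives a perverse sheaf. By base change, the result here is $\Phi_iK$. Thus $\Phi_1\cdots\Phi_mK$ is a perverse sheaf on a point, that is, a vector space in degree $0$. By the projection formula it is the complex whose Euler characteristic defines $\rho(K)$.
\end{proof}

The next claim is where the degree of the factors is used.

\begin{claim}\label{cla-one}
Let $M$ be a perverse sheaf on $\A^1$ over an algebraically closed field $k\supset\F_q$, and let $\cL$ be the sheaf of a factor of degree $D$. Put $h^j=\dim H^j_c(\A^1,M\otimes\cL)$. Then $h^j=0$ for $j\ne0,1$, and
$$h^0\le(D+2)\,\rho(M),\qquad h^1\le\frac{\rho(M)}{D-1}.$$
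\end{claim}

\begin{proof}
Tensoring with $\cL$ amounts to restricting to an affine open set, tensoring with a lisse sheaf, and extending by zero. So it is exact on perverse sheaves, and the vanishing follows from Lemma~\ref{lem-perv}(3). In a short exact sequence, $h^0$ and $h^1$ are subadditive and $\rho$ is additive. We may therefore assume that $M$ is simple. For a skyscraper we have $\rho(M)=1$, $h^0\le1$ and $h^1=0$. So let $M=\cF[1]$, where $\cF$ is an irreducible middle extension of rank $r\geq1$ with slopes $\lambda_1,\ldots,\lambda_r$ at infinity. Note that $c(\cF)\ge0$.

We first compute $\rho(M)$. Let $\tau=az^e+bz$ with $a,b\in k$ and $a\ne0$. Twisting by $\cL_\psi(\tau)$ preserves $c(\cF)$, and it replaces each $\lambda_i\ne e$ by $\max\{\lambda_i,e\}$. Let $V$ be an irreducible constituent of slope $e$ of the action of wild inertia at infinity. Suppose that the slope of $V$ drops below $e$ for two twists $\tau,\tau'$ with $a\ne a'$. Then the ramification group of upper index $e$ acts trivially on $V\otimes\cL_\psi(\tau)$ and on $V\otimes\cL_\psi(\tau')$, hence on $\cL_\psi(\tau-\tau')$. This is impossible, since the last sheaf has slope $e$. So a drop occurs for at most $r$ values of $a$. Taking $(a,b)$ general in (\ref{eq-gos}) gives
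\begin{equation}\label{eq-rho}
\rho(M)=c(\cF)+\sum_{i=1}^r\big(\max\{\lambda_i,e\}-1\big)\ \ge\ r.
\end{equation}

Now $h^1=\dim H^2_c(\A^1,\cF\otimes\cL)$ is the dimension of the coinvariants of an irreducible representation. It is $1$ if $\cF$ is isomorphic to the dual of $\cL$ on a dense open set, and $0$ otherwise. In the first case $r=1$. For an additive factor we then have $c(\cF)=0$ and $\lambda_1=D$, so $\rho(M)=D-1$. For a multiplicative factor we have $c(\cF)=D$ and $\lambda_1=0$, so $\rho(M)=D+e-1$. This proves the bound on $h^1$.

To bound $h^0$, apply (\ref{eq-gos}) to $h^0-h^1=-\Eu(\A^1,\cF\otimes\cL)$. An additive factor preserves $c(\cF)$ and replaces $\lambda_i$ by a slope that is at most $\max\{\lambda_i,D\}\le\lambda_i+D$. A multiplicative factor preserves all slopes and Swan conductors, and increases $c(\cF)$ by at most $r$ at each of the $D$ points $y_j$. In both cases (\ref{eq-rho}) gives
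$$h^0-h^1\le\rho(M)+Dr\le(D+1)\rho(M).$$
Since $h^1\le1\le\rho(M)$, the bound on $h^0$ follows.
\end{proof}

The functors $\Phi_i$ allow us to apply this one-variable estimate in any dimension, with the same constants.

\begin{claim}\label{cla-many}
Let $K$ be a perverse sheaf on $\A^m$, and let $\cL_1,\ldots,\cL_m$ be the sheaves of factors of degree $D$. For every real $t>0$,
$$\sum_jt^j\dim H^j_c\big(\A^m,K\otimes(\cL_1\boxtimes\cdots\boxtimes\cL_m)\big)\le\rho(K)\Big(D+2+\frac t{D-1}\Big)^m.$$
\end{claim}

\begin{proof}
We use induction on $m$. For $m=0$ both sides equal $\dim K$. For $m\ge1$, let
$$N=R\pi_{1!}\big(K\otimes\cL_1(x_1)\big).$$
The complex $K\otimes\cL_1(x_1)$ is perverse by Lemma~\ref{lem-perv}(2). So $N$ has only two perverse cohomology sheaves, $N^0$ and $N^1$.

Put $M=\Phi_2\cdots\Phi_mK$. By Claim~\ref{cla-exact}, this is a perverse sheaf on $\A^1$, over a larger algebraically closed field, and $\rho(M)=\rho(K)$. By the projection formula we may integrate over the variables in either order, so
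$$\Phi_2\cdots\Phi_mN\cong R\Gamma_c(\A^1,M\otimes\cL_1).$$
Take cohomology in degree $j\in\{0,1\}$. As the $\Phi_i$ commute with perverse cohomology, we get
$$\rho(N^j)=\dim\Phi_2\cdots\Phi_mN^j=\dim H^j_c(\A^1,M\otimes\cL_1).$$
Claim~\ref{cla-one} now gives
\begin{equation}\label{eq-step}
\rho(N^0)\le(D+2)\rho(K),\qquad\rho(N^1)\le\frac{\rho(K)}{D-1}.
\end{equation}

Let $\cL'=\cL_2\boxtimes\cdots\boxtimes\cL_m$. The groups in the claim are $H^j_c(\A^{m-1},N\otimes\cL')$. The distinguished triangle $N^0\to N\to N^1[-1]$ shows that
$$\dim H^j_c(N\otimes\cL')\le\dim H^j_c(N^0\otimes\cL')+\dim H^{j-1}_c(N^1\otimes\cL').$$
Multiply by $t^j$, sum over $j$, and apply the induction hypothesis to $N^0$ and $N^1$. The result is at most
$$\big(\rho(N^0)+t\rho(N^1)\big)\Big(D+2+\frac t{D-1}\Big)^{m-1},$$
and (\ref{eq-step}) completes the proof.
\end{proof}

Now let $f$ be an output of a program of length at most $s$ with nonempty domain $U$, and take $k=\overline{\F}_q$. Let $K$ be the extension by zero of $\cL_\psi(f)[n]$ from $U$ to $\A^n$. It is perverse because $U$ is smooth and affine.

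\begin{claim}\label{cla-small}
We have $\rho(K)\le3\cdot5^{n+2s}$.
\end{claim}

\begin{proof}
We may assume that the program has length exactly $s$. Substitute a general point $(a,b)\in k^{2n}$ in the definition of $\rho$. Then $\rho(K)$ is, up to sign, the Euler characteristic of $\cL_\psi(f+\sum_i\tau_i(x_i))$ on $U$. Identify $U$ with the subvariety of $\A^{n+s}$ defined by the $s$ equations of the program, which have degree at most two. In these coordinates $f$ is an affine form, so $f+\sum_i\tau_i(x_i)$ has degree at most three. Apply Theorem~\ref{thm-katz} with $N=n+s$, $r=s$ and $d=3$.
\end{proof}

Let $\cL_i$ be the sheaf of $\varphi_i$, and let $X\subset U$ be the open set on which all the $\cL_i(x_i)$ are nonzero. The sheaf $\cF=\cL_\psi(f)\otimes(\cL_1\boxtimes\cdots\boxtimes\cL_n)$ is lisse and pure of weight $0$ on $X$, and
$$H^{n+j}_c(X,\cF)=H^j_c\big(\A^n,K\otimes(\cL_1\boxtimes\cdots\boxtimes\cL_n)\big).$$
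Theorem~\ref{thm-deligne} and Claim~\ref{cla-many}, with $t=\sqrt q$, give
$$\Big|\sum_{x\in U(\F_q)}\psi(f(x))\prod_i\varphi_i(x_i)\Big|\le q^{n/2}\rho(K)\Big(D+2+\frac{\sqrt q}{D-1}\Big)^n.$$
Divide by $q^n$ and use Claim~\ref{cla-small}. Since $D\ge4$,
$$\Big|\E_x\Big[\one_U(x)\psi(f(x))\prod_i\varphi_i(x_i)\Big]\Big|\le3\cdot25^s\Big(\frac{5(D+2)}{\sqrt q}+\frac5{D-1}\Big)^n\le3\cdot25^s\Big(\frac{15}\Delta\Big)^n.$$
This also holds trivially when $U$ is empty. By Lemma~\ref{lem-leaf}, it bounds the contribution of each leaf of $T$. There are at most $2^s$ leaves, which proves the first assertion of the theorem.

For the second assertion, the hypotheses give $50^s\le\Delta^{0.283n}$ and $3\cdot15^n\le45^n\le\Delta^{0.212n}$. So the bound is at most $\Delta^{-0.505n}$. \qed

\section{Explicitness and tightness}\label{sec-explicit}

The only parameter left to choose is the exponent.

\begin{lem}\label{lem-D}
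For every $q\ge2^{105}$, one of $\lfloor q^{1/4}\rfloor$ and $\lfloor q^{1/4}\rfloor-1$ is an integer $D$ prime to $q$ for which $\Delta=D\ge\max\{2^{26},q^{1/5}\}$.
\end{lem}

\begin{proof}
The prime $p$ cannot divide two consecutive integers. Since $D\le q^{1/4}$ we have $\Delta=D$. The lower bounds follow from $D\ge q^{1/4}-2$.
\end{proof}

Repeated squaring computes $P_D$ and $G$ with at most $2n\log D$ products. So both are explicit, and Theorem~\ref{THM-main} determines the complexity of the function $P_D$ up to a constant factor whenever $2^{26}\le D\le q^{1/2-\eps}$, with $\eps>0$ fixed and $q$ large. Some condition on divisibility by $p$ is needed, because $P_p=(x_1+\cdots+x_n)^p$.

To go beyond the order $n\log q$ one would have to prove a new Boolean lower bound. Let $q=2^r$. The $r$ bits of an element $z\in\F_q$ are $\F_q$-linear combinations of $z,z^2,\ldots,z^{2^{r-1}}$, and each binary Boolean gate can be simulated with one product. Thus a function $\F_q^n\to\F_q$ whose bits have a Boolean circuit with $g$ gates has an arithmetic circuit with at most $nr+g$ products. A lower bound of $\omega(n\log q)$ products would therefore be a superlinear lower bound for Boolean circuits on $nr$ input bits. In particular, this applies to any superlinear bound over a fixed field of characteristic two.

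\section{Proofs of Theorems~\ref{THM-main}, \ref{THM-res} and \ref{THM-prg}}\label{sec-final}

\begin{proof}[Proof of Theorem~\ref{THM-main}]
By orthogonality of characters,
$$\Pr[T(x)=P_D(x)]=\frac1q\sum_{\theta\in\F_q}\E_x\Big[\psi(\theta T(x))\prod_i\psi(-\theta x_i^D)\Big].$$
The term $\theta=0$ contributes $1/q$. For $\theta\ne0$ the function $\psi(-\theta z^D)$ is a factor of degree $D$, so the expectation has absolute value at most $\Delta^{-n/2}$ by Theorem~\ref{thm-corr}. Similarly,
$$\Pr[x\text{ reaches }S\text{ and }P_D(x)=u]=\frac1q\sum_{w\in\F_q}\psi(-wu)\sum_{v\in S}\E_x\Big[\one_v(x)\prod_i\psi(wx_i^D)\Big].$$
The term $w=0$ is $\frac1q\Pr[x\text{ reaches }S]$. Theorem~\ref{thm-corr}, with $\theta=0$, bounds each of the other inner sums by $\Delta^{-n/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM-res}]
We first treat a function of the form
\begin{equation}\label{eq-prod}
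R(x)=\kappa\prod_{i=1}^n\prod_{j=1}^D(x_i-y_j)^{m_j},
\end{equation}
where $\kappa\ne0$, the $y_j\in\F_q$ are distinct, $m_j\in\{1,2,-2\}$, and $D\in\{n,2n\}$. Here $\Delta\ge\min\{n,n^{\eps/2}/2\}$, which exceeds $2^{26}$ for large $n$. Call $x$ {\em good} if no $x_i$ equals any $y_j$. Let $T$ be a tree of cost at most $\frac1{20}n\log\Delta$. Summing over all multiplicative characters, we have
$$\Pr[x\text{ is good and }T(x)=R(x)]=\frac1{q-1}\sum_\chi\E_x\big[\one_{\rm good}(x)\,\chi(T(x))\,\overline\chi(R(x))\big].$$
At most two characters satisfy $\chi^2=1$. For any other $\chi$, the function $\one_{\rm good}\cdot\overline\chi(R)$ is a constant of modulus one times a product of multiplicative factors of degree $D$. Expand $\chi(z)=\sum_\theta c_\theta\psi(\theta z)$. By Parseval and Cauchy--Schwarz, $\sum_\theta|c_\theta|\le\sqrt q\le2^{n/2}$. So Theorem~\ref{thm-corr} gives
\begin{equation}\label{eq-agree}
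\Pr[x\text{ is good and }T(x)=R(x)]\le\frac2{q-1}+2^{n/2}\Delta^{-n/2}=o(1).
\end{equation}
Since $\log\Delta=\Omega_\eps(\log n)$, it remains to turn a tree of cost $s$ for either function in the theorem into a tree of cost $O(s+1)$ that violates (\ref{eq-agree}). We will use that $3n$ random elements of $\F_q$ are distinct with probability $1-O(n^2/q)=1-o(1)$.

Suppose that $T$ computes the resultant on half of the inputs. By averaging, we can fix distinct $y_1,\ldots,y_n$ so that, for at least a third of all $x$, the point $x$ is good and $T(x,y)$ is correct. The resultant then has the form (\ref{eq-prod}) with $D=n$, as required.

Suppose that $T$ computes the discriminant on half of the inputs. Choose $x,y,y'\in\F_q^n$ independently. By convexity, $T$ is correct on both $(x,y)$ and $(x,y')$ with probability at least $1/4$. So we can fix $y$ and $y'$ such that, for at least a fifth of all $x$, both answers are correct and all $3n$ coordinates are distinct. For these $x$ the ratio of the two answers is
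$$\kappa\prod_{i=1}^n\prod_{j=1}^n(x_i-y_j)^2(x_i-y'_j)^{-2},$$
where $\kappa\ne0$ depends only on $y$ and $y'$. This has the form (\ref{eq-prod}) with $D=2n$. A tree of cost $2s+3$ runs $T$ twice, tests the second answer for zero, and outputs the ratio when it is defined.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM-prg}]
Take $D$ from Lemma~\ref{lem-D} and $G$ from Section~\ref{sec-construction}. Write $x^D$ for the vector of $D$th powers, and let $I(x,w)$ indicate that the tree accepts $(x,w)\in\F_q^n\times\F_q^m$. Then
$$\E_x[I(G(x))]=q^{-m}\sum_{w,c\in\F_q^m}\psi(-c\cdot w)\,\E_x\big[I(x,w)\,\psi(c^tAx^D)\big].$$
The terms with $c=0$ add up to the probability of accepting a uniform point.

Let $c\ne0$. The entries of $c^tA$ are the values at $r_1,\ldots,r_n$ of a nonzero polynomial of degree less than $m$, so $n'\ge n/2$ of them are nonzero. Fix $w$, and fix the variables $x_i$ that correspond to the zero entries. What remains is a tree in $n'$ variables, of cost at most $\frac1{200}n\log q\le\frac1{20}n'\log\Delta$. The function $\psi(c^tAx^D)$ becomes a product of $n'$ additive factors of degree $D$. By Theorem~\ref{thm-corr}, the expectation has absolute value at most $\Delta^{-n'/2}\le q^{-n/20}$. The total contribution of the terms with $c\ne0$ is therefore at most $q^m\cdot q^{-n/20}\le q^{-n/40}$.
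\end{proof}

\end{document}
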